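# Extremals for Adams' inequality exist in every order and dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the supremum in Adams' sharp exponential inequality on $W_0^{m,n/m}(\Omega)$ is attained for all integers $1\le m<n$ and every open set $\Omega\subset\mathbb R^n$ of finite measure. All maximizing sequences are precompact. For $m\ge2$, attainment was known only when $n=2m$ and $\Omega$ is smooth and bounded. The theorem also covers singular weights and all isotropic operators of order $m$.

## 1. Introduction

Throughout, $1\le m<n$ are integers, $p=n/m$, $q=n/(n-m)$, and $\Omega\subset\mathbb R^n$ is a nonempty open set of finite measure. Let $\nabla^m=\Delta^{m/2}$ for even $m$ and $\nabla^m=\nabla\Delta^{(m-1)/2}$ for odd $m$. Extending Moser's theorem [M], Adams [A] found the largest constant $\beta(m,n)$ such that

$$\sup_{u\in W_0^{m,p}(\Omega),\ \|\nabla^m u\|_p\le1}\ \int_\Omega e^{\beta(m,n)|u|^q}\,dx<\infty. \tag{1.1}$$

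Fontana and Morpurgo [FM] extended Adams' method to general measure spaces. Their results include (1.1) with the weight $|x|^{\lambda-n}$, $0<\lambda\le n$, and the constant $\frac\lambda n\beta(m,n)$; see also [AS, LL].

The functional in (1.1) is not weakly continuous, and it is a long-standing question whether the supremum is attained. To our knowledge, the best previous results are the following.

* **First order.** Attainment was proved by Carleson and Chang [CC] on balls and by Struwe [St] on domains close to a ball. It was proved on bounded domains by Flucher [Fl] for $n=2$ and by Lin [L] for all $n$. The weighted case is due to Csató and Roy [CR] and to Csató, Nguyen and Roy [CNR].
* **Higher order, $p=2$.** On smooth bounded domains, Lu and Yang [LY] treated $(m,n)=(2,4)$, and DelaTorre and Mancini [DM] treated $n=2m$. Wang and Zhu [WZ] recently treated the weighted case for $(m,n)=(2,4)$.
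* **Higher order, $p\ne2$.** De Oliveira and Macedo [OM] bounded the concentration level. They also found extremals for the different problem with Navier boundary conditions, for $m=2$ on balls of large dimension. Attainment in (1.1) remained open, even on a ball.

We settle the question in all cases.

Let $P=\sum_{|\alpha|=m}P_\alpha\partial^\alpha\ne0$ act on real functions, with constant coefficients in a finite-dimensional Euclidean space. Call $P$ *isotropic* if $|P(u\circ R)|=|Pu|\circ R$ for all smooth $u$ and all $R\in O(n)$. Examples are $\nabla^m$ and the full tensor $D^m$ of derivatives of order $m$. Put

$$\ell(x)=\log(1/|x|),\qquad \omega=|S^{n-1}|.$$

For isotropic $P$ we have $|P\ell|=\kappa|x|^{-m}$ with a constant $\kappa$.

**Theorem 1.** *Let $P$ be isotropic, let $0<\lambda\le n$, and put $\beta_*=\lambda(\omega\kappa^p)^{q-1}$. For every nonempty open set $\Omega$ of finite measure, the supremum*

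$$\sup_{u\in W_0^{m,p}(\Omega),\ \|Pu\|_p\le1}\ \int_\Omega e^{\beta_*|u|^q}\,|x|^{\lambda-n}\,dx$$

*is attained. Every maximizing sequence has a subsequence converging strongly in $W_0^{m,p}(\Omega)$ to a maximizer.*

The constant $\beta_*$ is sharp if $\lambda=n$ or $0\in\Omega$. Thus $P=\nabla^m$, $\lambda=n$ gives exactly (1.1). For $P=D^m$, $\lambda=n$, the sharp inequality is due to Shafrir and Spector [SS].

The compactness assertion also extends to all orders the local maximizers that Struwe [St] found beyond the critical constant.

**Corollary 2.** *There is $\beta^*>\beta_*$ such that, for $\beta_*\le\beta<\beta^*$, the functional $\int_\Omega e^{\beta|u|^q}|x|^{\lambda-n}dx$ has a local maximizer on the sphere $\|Pu\|_p=1$ of $W_0^{m,p}(\Omega)$.*

**Method.** The usual approach, following [CC], computes the concentration level and beats it with a test function built from a limiting bubble and a Green function. For $p\ne2$ and $m\ge2$, both objects solve quasilinear equations of order $2m$. We instead modify the maximizing sequence itself.

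A noncompact maximizing sequence consists of an outer part, a long logarithmic neck and a bubble. We shorten the neck to length comparable to $T$. This gains $cT^{1-q}$ in the outer part, as in the classical test function computations. In the bubble, the first-order changes of height and energy cancel exactly.

The remaining cost is at most $C\varepsilon N(T)-\frac12N(72T)$, up to exponentially small terms. Here $\varepsilon$ is arbitrarily small, and $N(T)$ measures how far the middle of the neck is from a logarithm. This cost cannot exceed the gain for all large $T$. We choose the cutting annuli by averaging, as in De Giorgi's slicing argument.

## 2. Preliminaries

### The representation formula

We have $\ell\in W^{m,1}_{\rm loc}$, and its Fourier transform is a nonzero multiple of $|\xi|^{-n}$ away from $0$. Hence $P\ell\ne0$, that is, $\kappa>0$. Multiplying $P$ by a constant, we assume $\omega\kappa^p=1$, so that $\beta_*=\lambda$. Set

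$$\Phi=P\ell,\qquad K=|\Phi|^{p-2}\Phi,\qquad \mathcal Kf(x)=\int K(y-x)\cdot f(y)\,dy .$$

The kernel $K$ is smooth away from $0$ and homogeneous of degree $m-n$, and

$$|K|^q=|\Phi|^p=K\cdot\Phi=\omega^{-1}|x|^{-n}.$$

**Lemma 3.** *If $g\in C_c^\infty(\mathbb R^n)$, then $g=\mathcal KPg$. The same holds a.e. for compactly supported $g\in W^{m,1}$.*

*Proof.* By mollification and translation, it suffices to treat smooth $g$ at $x=0$. Polarizing the isotropy condition gives $K\cdot P(g\circ R)=(K\cdot Pg)\circ R$. So we may average over $O(n)$ and assume $g=G(\ell)$.

Then $Pg=\sum_{j=1}^mG^{(j)}(\ell)\Psi_j$, where $\Psi_j$ is homogeneous of degree $-m$ and $\Psi_1=\Phi$. In polar coordinates,

$$\int K\cdot Pg=\sum_{j=1}^m\Big(\int_{S^{n-1}}K\cdot\Psi_j\Big)\int_{\mathbb R}G^{(j)}(t)\,dt=G(+\infty)=g(0),$$

because all derivatives of $G$ vanish at $\pm\infty$. ∎

The Hardy–Littlewood–Sobolev and Calderón–Zygmund theorems give

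$$\|D^j\mathcal Kf\|_{n/j}\le C\|f\|_p\quad(1\le j\le m),\qquad \mathcal K:L^s(B)\to W^{m,s}(B)\ \text{ is bounded} \tag{2.1}$$

for every ball $B$ and $1<s<\infty$. Together with Poincaré's inequality, this shows that $\|Pu\|_p$ is an equivalent norm on $W_0^{m,p}(\Omega)$.

### Adams' inequality

Write $d\nu=|x|^{\lambda-n}dx$. We use the following known result.

**Theorem A** ([A], [FM]). *Let $Y\subset\mathbb R^n$ have finite positive measure. Let $f$ vanish outside $Y$, with $\|f\|_p\le1$, and let $w=\mathcal Kf$. Then*

$$\int_Ye^{\lambda|w|^q}d\nu\le C. \tag{A1}$$

*Moreover, let $w^*$ be the decreasing rearrangement of $|w|$ on $(Y,\nu)$, and let $F(y)=y-\lambda w^*(e^{-y})^q$ for $y>-\log\nu(Y)$. Then*

$$|\{y:F(y)\le s\}|\le C(1+s)\qquad(s\ge0). \tag{A2}$$

*The constants do not depend on $f$.*

Statement (A1) is [FM, Theorem 1] for the kernel $|K(y-x)|$. The parameters there are $A=1/n$, $\beta=q$ and $\beta_0=q\lambda/n$. Statement (A2) is the level-set estimate of the Adams–Garsia lemma: by [FM, (30)–(34)], our $F$ dominates the function $F$ of that paper, which satisfies [FM, (36)]. For $\lambda=n$, see also [A, Lemma 1 and its proof]. We will also use (A1) for Lebesgue measure, with exponent $n$.

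A smooth truncation of $\ell$ at height $L$, supported in a fixed small ball, has $\int|Pu|^p=L+O(1)$. This gives the sharpness of $\beta_*$ stated above.

### Convexity

For vectors $\xi,\zeta$ put

$$\mathcal D(\xi,\zeta)=|\zeta|^p+(p-1)|\xi|^p-p|\xi|^{p-2}\xi\cdot\zeta\ \ge0 .$$

Thus $\mathcal D(0,\zeta)=|\zeta|^p$. Taylor's formula gives the standard equivalence

$$\mathcal D(\xi,\zeta)\asymp(|\xi|+|\zeta-\xi|)^{p-2}|\zeta-\xi|^2 .$$

In particular,

$$|\zeta|^p\le C\,\mathcal D(\xi,\zeta)\quad\text{if }|\zeta|\ge2|\xi| . \tag{2.2}$$

The function $\varphi(s)=s^2(1+s)^{p-2}$ is increasing and convex on $[0,\infty)$, and $\varphi(2s)\le C\varphi(s)$. A linear operator $\mathcal T$ that is bounded on both $L^2$ and $L^p$ satisfies

$$\int\varphi(|\mathcal Tf|)\le C\int\varphi(|f|). \tag{2.3}$$

For $p\ge2$, this follows from $\varphi(s)\asymp s^2+s^p$. For $p<2$, use $\varphi(s)\asymp\min(s^2,s^p)$ and split $f$ at height $1$.

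### Notation

Let $B(s)=\{|x|<s\}$, and let $\langle g\rangle_Y$ be the Lebesgue mean of $g$ on $Y$. For $t\in\mathbb Z$ put

$$A_t=\{t\le\ell<t+1\},\qquad A=A_0,\qquad A^*=A_{-1}\cup A_0\cup A_1,\qquad g_{[t]}(x)=g(e^{-t}x).$$

Derivatives of $g_{[t]}$ are taken after rescaling. The norms $\|Pg\|_p$ and $\|D^jg\|_{n/j}$ are scale invariant, and $\int_{A_t}|\Phi|^p=1$. On each $A_t$ the density of $\nu$ is comparable to a constant, and $\nu(A_t)\asymp e^{-\lambda t}$. Finally, put

$$E(u)=\int|Pu|^p,\qquad J(u)=\int(e^{\lambda|u|^q}-1)\,d\nu,\qquad S=\sup_{u\in W_0^{m,p}(\Omega),\,E(u)\le1}J(u)\in(0,\infty).$$

## 3. A noncompact sequence follows one logarithm

By convexity, $J(u)\le S\|Pu\|_p^q$ on the unit ball. So maximizers have norm one, and the norms along a maximizing sequence tend to one. By normalization, density and Fatou's lemma, it suffices to consider sequences

$$u_k\in C_c^\infty(\Omega),\qquad E(u_k)=1,\qquad J(u_k)\to S .$$

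Suppose that the functions $e^{\lambda|u_k|^q}$ are uniformly integrable on $(\Omega,\nu)$. A subsequence of $(u_k)$ converges weakly and a.e. to some $u$, and Vitali's theorem gives $J(u)=S$. Then $E(u)=1$, and the convergence is strong by uniform convexity. Theorem 1 follows in this case.

**From now on we assume that uniform integrability fails, and we derive a contradiction.** We pass to subsequences freely and usually omit the index $k$. Positive constants $c,C$ never depend on $k$, on annulus indices, or on the parameters $T,\varepsilon$ introduced later, unless a subscript says so.

For an integer $L$, let $\Phi_L$ and $K_L$ be $\Phi$ and $K$ multiplied by the indicator of $\{0\le\ell<L\}$.

**Lemma 4.** *After changes of sign, and translations if $\lambda=n$, there are integers $L=L_k\to\infty$ such that $v=L^{1/p}u_k$ satisfies*

$$E(v)=L,\qquad \int_{\mathbb R^n}\mathcal D(\Phi_L,Pv)\,dx=p\Big(L-\int K_L\cdot Pv\Big)\le C. \tag{3.1}$$

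When we translate $u_k$, we also translate $\Omega$. This changes neither $|\Omega|$ nor $S$.

*Proof.* Let $F_k$ be the function in Theorem A for $w=u_k$ and $Y=\Omega$. Since uniform integrability fails, there are $y_k\to\infty$ with $\int_{y_k}^\infty e^{-F_k}\ge c$. By (A2),

$$\int_{\{F_k>s\}}e^{-F_k}\le C(1+s)e^{-s}.$$

Hence, for a fixed large $s$, there is $y>y_k$ with $F_k(y)\le s$. Put $L=\lfloor(y-s)/\lambda\rfloor$ and $r=e^{-L}$. Then $\nu\{|u_k|^q\ge L\}\ge e^{-y}\ge cr^\lambda$. After a change of sign, the set $G=\{v\ge L\}$ satisfies $\nu(G)\ge cr^\lambda$.

Suppose that $\lambda<n$. The Lebesgue case of (A1) gives $|G|\le Cr^n$. For a large constant $R$, the parts of $G$ in $\{|x|>Rr\}$ and $\{|x|<r/R\}$ therefore carry at most half of $\nu(G)$, and we discard them. For every $\lambda$ we now have $|G|\ge cr^n$.

Put $f=Pv$ and

$$\Lambda(x)=\int\mathcal D\big(\Phi_L(y-x),f(y)\big)\,dy=p\Big(L-\int K_L(y-x)\cdot f(y)\,dy\Big).$$

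Let $f^\sharp=f\,1_{\{|f|>2\kappa r^{-m}\}}$. By (2.2), for every $x$,

$$\|f^\sharp\|_p^p\le C\Lambda(x),\qquad \int_{|y-x|>1}|f|^p\le\Lambda(x).$$

By Young's inequality, $g=(|K|1_{B(r)})*|f^\sharp|$ satisfies $\|g\|_p^p\le Cr^n\|f^\sharp\|_p^p$. So there is $x_0\in G$ with $g(x_0)\le C\|f^\sharp\|_p$.

Split $v(x_0)=\mathcal Kf(x_0)$ at the distances $r$ and $1$ from $x_0$. The inner part is at most $C+g(x_0)$. The outer part is at most $C|\Omega|^{1/q}\Lambda(x_0)^{1/p}$. Thus

$$L\le v(x_0)\le L-\Lambda(x_0)/p+C+C\Lambda(x_0)^{1/p},$$

and so $\Lambda(x_0)\le C$. If $\lambda=n$, we translate $x_0$ to $0$.

If $\lambda<n$, then $|x_0|\le Rr$. By (2.2), $\|f\|_{L^p(x_0+A_t)}\le C$ for all $t$. The $L^q(x_0+A_t)$ norm of $K_L(\cdot-x_0)-K_L$ is zero for $t\le-2$, bounded for $t=-1,0$, and at most $Ce^{-|L-t|}$ for $t\ge1$. The last bound follows from the mean value theorem for $t\le L-C$, and from $|K_L|\le Cr^{m-n}$ for larger $t$. Hölder's inequality on each annulus gives $|\Lambda(0)-\Lambda(x_0)|\le C$. ∎

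## 4. Estimates on annuli

Define

$$a_t=\int_{A_t}\mathcal D(\Phi_L,Pv),\qquad \alpha_t=(a_{t-1}+a_t+a_{t+1})^{1/p}.$$

By (3.1), (2.2) and scaling,

$$\sum_{t\in\mathbb Z}a_t\le C,\qquad \|Pv\|_{L^p(A_t)}\le C\quad(t\in\mathbb Z), \tag{4.1}$$

$$a_t\asymp\int_A\varphi\big(|P(v-\ell)_{[t]}|\big)\quad(0\le t<L). \tag{4.2}$$

Put $\ell_L=\min(\ell,L)$ and $z=v-\ell_L$. For $t\ge0$ put

$$\mu_t=\langle z\rangle_{A_t},\qquad \sigma(t)=\min(t,|L-t|),\qquad b_t=e^{-\sigma(t)}+\sum_{0\le i<L}e^{-|i-t|}a_i .$$

**Lemma 5.** *The following hold for integers $t\ge0$.*

(a) $\langle\exp(c|z-\mu_t|^q)\rangle_{A_t}\le C$.

(b) *For measurable $Y\subset A$ and $1\le j\le m$,*
$$\|D^jv_{[t]}\|_{L^{n/j}(Y)}\le C\big(\alpha_t+|Y|^{1/(2n)}\big).$$

(c) *For $1\le t\le L-2$,*
$$\sum_{j=0}^m\int_A\varphi\big(|D^j(z-\mu_t)_{[t]}|\big)\le Cb_t.$$

(d) *For every $\delta>0$, $|\mu_t|\le\delta\sigma(t)+C_\delta$. If $t\ge L$, then also $|\mu_t|\le C+C\sigma(t)^{1/q}$.*

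(e) *For all $\gamma,\delta>0$ and all $k\ge k(\gamma,\delta)$,*
$$\big\langle\exp\big(\gamma|z|+\gamma L^{1-q}|z|^q\big)\big\rangle_{A_t}\le C_{\gamma,\delta}\,e^{\delta\sigma(t)}.$$

*Proof.* Let $g\in W^{m,1}$ have compact support. Lemma 3 gives

$$g_{[t]}=\mathcal K(1_{A^*}Pg_{[t]})+H\quad\text{on }A, \tag{4.3}$$

where, for $1\le j\le m$,

$$\sup_A|D^jH|\le C\int\frac{|Pg_{[t]}(y)|}{(1+|y|)^{n-m+1}}\,dy\le C\sum_{i\in\mathbb Z}e^{-|i-t|}\|Pg_{[i]}\|_{L^1(A)} . \tag{4.4}$$

The second inequality follows by rescaling each annulus and using $n-m\ge1$. Since $A$ is a connected annulus, the oscillation of $H$ on $A$ obeys the same bound.

(a) Take $g=v$. By (4.1), the right side of (4.4) is bounded. Apply the Lebesgue case of (A1) on $A^*$ to the first term of (4.3). Finally, $\ell_L$ oscillates by at most $1$ on $A_t$.

(b) Again take $g=v$, and split $1_{A^*}Pv_{[t]}$ according to whether $|Pv_{[t]}|>2|\Phi|$. By (2.2), the large part has $L^p$ norm at most $C\alpha_t$, so (2.1) bounds its contribution by $C\alpha_t$. The bounded part and $H$ contribute a function bounded in $L^{2n}(A)$. Hölder's inequality on $Y$ finishes the proof.

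(c) Take $g=v-\psi\ell$, where $\psi\in C_c^\infty(B(2))$ equals $1$ on $B(1)$. Then $g_{[t]}=z_{[t]}$ on $A^*$. Apply (2.3) to the operators

$$f\mapsto D^j\big(\mathcal Kf-\langle\mathcal Kf\rangle_A\big),\qquad 0\le j\le m,$$

which map $L^s(A^*)$ boundedly to $L^s(A)$ by (2.1). By (4.2), the first term of (4.3) contributes at most $C\alpha_t^p\le Cb_t$.

The norms $\|Pg_{[i]}\|_{L^1(A)}$ are bounded for all $i$. For $0\le i<L$, Jensen's inequality gives $\varphi(\|Pg_{[i]}\|_{L^1(A)})\le Ca_i$. Applying Jensen's inequality to the sum in (4.4), we find that $H$ also contributes at most $Cb_t$.

(d) The averaged kernel $\bar K(y)=\langle K(y-\cdot)\rangle_A$ satisfies

$$|\bar K(y)-K(y)1_{\{|y|>1\}}|\le C(1+|y|)^{m-n-1}.$$

By the second inequality in (4.4), $\langle v\rangle_{A_t}=\int_{\{\ell<t\}}K\cdot Pv+O(1)$. The region $|y|>1$ contributes $O(1)$, by (3.1) and $|\Omega|<\infty$. Therefore

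$$\mu_t=\sum_{0\le i<t}h_i+O(1),\qquad h_i=\int_{A_i}K\cdot(Pv-\Phi_L).$$

By (3.1), $\sum_{0\le i<L}h_i=O(1)$. So, up to sign and a bounded error, $\mu_t$ is also the sum of the $h_i$ with $i$ between $t$ and $L$. One of these two sums has $\sigma(t)$ terms.

For $0\le i<L$, (4.2) and the inequality $s\le\delta+C_\delta\varphi(s)$ give $|h_i|\le\delta+C_\delta a_i$ for every $\delta>0$. For $i\ge L$ we have $|h_i|\le a_i^{1/p}\le\delta+C_\delta a_i$. Summing gives the first assertion, and Hölder's inequality gives the second.

(e) Use $|z|\le|z-\mu_t|+|\mu_t|$. Since $L^{1-q}\to0$, part (a) handles the terms containing $z-\mu_t$. If $t\le L$, then $L^{1-q}|\mu_t|^q\le C|\mu_t|$. If $t\ge L$, then $L^{1-q}|\mu_t|^q\le CL^{1-q}(1+\sigma(t))$. Now apply (d) with a smaller $\delta$. ∎

## 5. The bubble carries the value $S$

Let $U=v_{[L]}-L$. Fix a smooth probability density $\rho$ supported in $B(1)$, and put $\rho_s=s^{-n}\rho(\cdot/s)$.

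**Lemma 6.** *For every integer $T\ge4$, the function $U_T=U*\rho_{e^{-T}}$ satisfies*

$$\liminf_{k\to\infty}\int_{B(e^T)}e^{\lambda qU_T}\,d\nu\ge S-Ce^{-cT}.$$

*Proof.* We first prove this with $U$ in place of $U_T$. We split $J(u_k)$ into three parts, using $|u_k|^q=L^{1-q}|v|^q$.

*The region $\ell<T$.* Here $v=\mathcal K(1_{\{\ell<T+1\}}Pv)+O_T(1)$, because $\|Pv\|_{L^1(B(1))}\le C$ by (4.1). Also $\|1_{\{\ell<T+1\}}Pv\|_p\le C_T$. By (A1),

$$\int_{\Omega\cap\{\ell<T\}}e^{c_T|v|^q}d\nu\le C_T.$$

By convexity, this region contributes at most $C_TL^{1-q}=o(1)$ to $J(u_k)$.

*The region $T\le\ell<L-T$.* On $B(1)$ we have $0\le\ell_L\le L$, and hence

$$|u_k|^q\le L^{1-q}\ell_L^q+C\big(|z|+L^{1-q}|z|^q\big). \tag{5.1}$$

Since $s-s^q\ge c\min(s,1-s)$ on $[0,1]$, we have $L^{1-q}\ell_L^q\le t-c\sigma(t)+C$ on $A_t$ for $0\le t<L$. Lemma 5(e) now gives $\int_{A_t}e^{\lambda|u_k|^q}d\nu\le Ce^{-c\sigma(t)}$. So this region contributes at most $Ce^{-cT}$.

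*The region $\ell\ge L-T$.* By scaling, its contribution is at most

$$\int_{B(e^T)}X_k\,d\nu,\qquad X_k=\exp\big(\lambda L(|1+U/L|^q-1)\big)\ge e^{\lambda qU}.$$

For fixed $T$, (5.1) and Lemma 5(e) show that $X_k$ is bounded in $L^2(B(e^T),\nu)$. Likewise $U=z_{[L]}+\min(\ell,0)$ is bounded in $L^1(B(e^T),\nu)$. Hence $X_k-e^{\lambda qU}\to0$ in measure, and therefore in $L^1$. This proves the assertion for $U$.

It remains to mollify. Since $q>1$, Lemma 5(e) with small $\delta$ gives

$$\nu(A_i)\,\langle e^{2\lambda qU}\rangle_{A_i}^{1/2}\le Ce^{-c|i|}\qquad(i\ge-T). \tag{5.2}$$

Thus the annuli with $i>T/2$ contribute at most $Ce^{-cT}$ to $\int e^{\lambda qU}d\nu$.

For $-T\le i\le T/2$, Lemma 5(b) gives

$$\|U-U_T\|_{L^n(A_i)}\le e^{-T}\|DU\|_{L^n(A_{i-1}\cup A_i\cup A_{i+1})}\le Ce^{-T}.$$

As $n\ge2$, it follows that $\langle|U-U_T|^2\rangle_{A_i}^{1/2}\le Ce^{-T/2}$. Now use

$$e^{\lambda qU_T}\ge e^{\lambda qU}\big(1-\lambda q|U-U_T|\big).$$

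By Cauchy–Schwarz and (5.2), the total loss on these annuli is at most $Ce^{-T/2}$. ∎

## 6. Shortening the neck

For positive integers $T$ put

$$N_k(T)=\sum_{T\le t<L-T}a_t .$$

After passing to a diagonal subsequence, $N(T)=\lim_kN_k(T)$ exists for every $T$, and $0\le N(T)\le C$.

**Proposition 7.** *There are $C_1,c_1>0$ such that, for every $\varepsilon\in(0,\frac1{10})$ and all integers $T\ge T_\varepsilon$,*

$$C_1\varepsilon N(T)\ge\tfrac12N(72T)+c_1T^{1-q}. \tag{6.1}$$

*Proof.* We fix $\varepsilon$, then a sufficiently large $T$, and then let $k\to\infty$. The symbol $o(1)$ refers to this last limit.

**Step 1. Straighten the neck.** The sum of the $b_t$ over $2T\le t<3T$ is at most $CN_k(T)+Ce^{-T}$. The same holds for $L-3T\le t<L-2T$. So we can choose $t_1$ in the first range and $t_2$ in the second with

$$b_{t_1}+b_{t_2}\le CN_k(T)/T+Ce^{-T}. \tag{6.2}$$

Put $\mu=\mu_{t_1}-\mu_{t_2}$. By Lemma 5(d), for every $\delta>0$,

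$$|\mu_{t_1}|+|\mu_{t_2}|\le\delta T+C_\delta . \tag{6.3}$$

Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,\frac13]$ and to $1$ on $[\frac23,\infty)$. Let $\chi_i=\chi(\ell-t_i)$ for $i=1,2$. Define

$$\mathcal G(w)=(1-\chi_1)v+\chi_1w,\qquad W_0=\ell_L+\mu_{t_1}+\chi_2(z-\mu_{t_2}).$$

The function $W_0$ is smooth on $\mathbb R^n$. It equals $\ell+\mu_{t_1}$ where $\ell\le t_2$, and it equals $v+\mu$ where $\ell\ge t_2+1$.

Let $\hat v=\mathcal G(W_0)$. Then $\hat v-v\in C_c^\infty(\mathbb R^n)$ equals $\mu$ near $0$, and $P(\hat v-v)$ is supported in $\Sigma=\{t_1\le\ell<t_2+1\}$. By Lemma 3, $\int_\Sigma K\cdot P(\hat v-v)=\mu$. The definition of $\mathcal D$ therefore gives the exact identity

$$E(\hat v)=L+p\mu-\sum_{t=t_1}^{t_2}a_t+\int_\Sigma\mathcal D(\Phi,P\hat v). \tag{6.4}$$

The function $\hat v-\ell-\mu_{t_1}$ equals $(1-\chi_1)(z-\mu_{t_1})$ on $A_{t_1}$, equals $\chi_2(z-\mu_{t_2})$ on $A_{t_2}$, and vanishes between these annuli. By Lemma 5(c), the last integral in (6.4) is at most $C(b_{t_1}+b_{t_2})$.

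**Step 2. Shorten and mollify.** Put

$$\tau=L-8T,\qquad W_1=(W_0)_{[\tau]}-\tau,\qquad s=e^{-9T},\qquad W=W_1*\rho_s .$$

Then $W_1=\ell+\mu_{t_1}$ where $\ell\le5T$, and $W_1(x)=U(e^{8T}x)+8T+\mu$ where $\ell\ge6T$. Consequently

$$W(x)=U_T(e^{8T}x)+8T+\mu\qquad\text{on }B(e^{-7T}). \tag{6.5}$$

Passing from $\hat v$ to $\mathcal G(W_1)$ removes $\tau$ annuli on which $P\hat v=\Phi$, and dilates the part inside them. Hence $E(\mathcal G(W_1))=E(\hat v)-\tau$.

Let $R=e^{-t_1-1}$. By Jensen's inequality,

$$\int_{B(R)}|PW|^p\le\int_{B(R+s)}|PW_1|^p=\int_{B(R)}|PW_1|^p+\log(1+s/R).$$

On $A_{t_1}$ the energy of $\mathcal G(W_1)$ is bounded, and $\|(W-W_1)_{[t_1]}\|_{C^m(A)}\le Ce^{-6T}$. So mollification increases the energy by at most $Ce^{-6T}$. Together with (6.2) and (6.4), this gives

$$E(\mathcal G(W))\le8T+p\mu-\sum_{t=t_1}^{t_2}a_t+\frac CTN_k(T)+Ce^{-T}. \tag{6.6}$$

We also need pointwise bounds. With $\ell_{8T}=\min(\ell,8T)$, we claim that for large $T$,

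$$|W-\ell_{8T}|\le\varepsilon T,\qquad |D^j(\chi_1W)|\le e^{10mT}\quad(1\le j\le m). \tag{6.7}$$

Indeed, $|W_1-\ell_{8T}|\le|\mu_{t_1}|+|\mu_{t_2}|+h$, where $h=|z_{[\tau]}|1_{\{\ell\ge5T\}}$. By Lemma 5(e), for every fixed $\gamma>0$,

$$\int_{\{\ell\ge5T\}}e^{\gamma h}dx\le C_\gamma\sum_{t\ge5T}e^{-nt+|t-8T|}\le C_\gamma .$$

By Jensen's inequality, $\langle h\rangle_B\le9nT/\gamma+C_\gamma$ for every ball $B$ of radius $s$. Taking $\gamma$ large and using (6.3), we get

$$\langle|W_1-\ell_{8T}|\rangle_B\le\delta T+C_\delta\qquad\text{for every fixed }\delta>0.$$

The function $\ell_{8T}$ oscillates by at most $2e^{-T}$ on $B$. This proves the first bound in (6.7). Differentiating the mollifier gives $|D^jW|\le CTs^{-j}$ on $B(1)$, which proves the second.

**Step 3. Restore the boundary condition.** The function $\mathcal G(W)$ need not be supported in $\Omega$, because the complement of $\Omega$ may meet the neck. We correct this with a cutoff that depends on $v$.

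Choose a smooth $\eta:\mathbb R\to[0,1]$ with $\eta=0$ on $(-\infty,\varepsilon]$, $\eta=1$ on $[1-\varepsilon,\infty)$, and $0\le\eta'\le1+3\varepsilon$. Put

$$V=\mathcal G\big(W\,\eta(v/\ell)\big).$$

Since $v$ is bounded, $\eta(v/\ell)$ vanishes near $0$. Thus $V$ is smooth. It vanishes wherever $v$ does, so $V\in C_c^\infty(\Omega)$. Moreover, $V=\mathcal G(W)$ outside the closed set

$$Z=\{0\}\cup\{\ell\ge t_1,\ v\le(1-\varepsilon)\ell\}.$$

Therefore $E(V)\le E(\mathcal G(W))+\int_Z|PV|^p$.

For $t\ge t_1$ let $Z_t=e^t(Z\cap A_t)\subset A$ and $\theta_t=|Z_t|^{1/(2n)}$. If $t\le L/2$, then $|z|\ge\varepsilon t$ on $Z\cap A_t$. Chebyshev's inequality and Lemma 5(e) give, for every fixed $M$,

$$\theta_t\le C_{M,\varepsilon}\,e^{-Mt}\qquad(t_1\le t\le L/2). \tag{6.8}$$

Let $\Gamma=1-\chi_1+\chi_1W\eta'(v/\ell)/\ell$. We claim that, for all $t\ge t_1$,

$$\|PV-\Gamma Pv\|_{L^p(Z\cap A_t)}\le\frac{C_\varepsilon}t\big(\alpha_t+e^{10mT}\theta_t\big). \tag{6.9}$$

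To prove this, rescale to $A$. Until the end of the proof of (6.9), all norms are taken over $Z_t$. Put $w=(v/\ell)_{[t]}$ and $Q=(\chi_1W)_{[t]}$.

Lemma 5(a),(d) gives $\|v_{[t]}\|_{2n}\le Ct$, and Lemma 5(b) gives $\|D^iv_{[t]}\|_{n/i}\le C$ for $1\le i\le m$. By Hölder's inequality,

$$\|D^iv_{[t]}\|_{n/j}\le Ct\theta_t\qquad(0\le i<j\le m). \tag{6.10}$$

All derivatives of $1/\ell_{[t]}=1/(t+\ell)$ of positive order are $O(t^{-2})$ on $A$. The Leibniz rule, (6.10) and Lemma 5(b) therefore give, for $1\le j\le m$,

$$\Big\|D^jw-\frac{D^jv_{[t]}}{\ell_{[t]}}\Big\|_{n/j}\le\frac{C\theta_t}t,\qquad \|D^jw\|_{n/j}\le\frac{C(\alpha_t+\theta_t)}t . \tag{6.11}$$

The difference $D^j(\eta(w))-\eta'(w)D^jw$ is a sum of products of at least two derivatives of $w$, of total order $j$, with coefficients bounded by $C_\varepsilon$. Since $\alpha_t+\theta_t\le C$, Hölder's inequality gives

$$\|D^j(\eta(w))-\eta'(w)D^jw\|_{n/j}\le\frac{C_\varepsilon(\alpha_t+\theta_t)}{t^2},\qquad \|D^j(\eta(w))\|_{n/j}\le C_\varepsilon . \tag{6.12}$$

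By (6.7), $|Q|\le9T$ and $|D^iQ|\le e^{10mT-t}$ for $1\le i\le m$. After rescaling, $PV-\Gamma Pv$ consists of four kinds of terms.

* Terms in which a derivative falls on $1-\chi_1$. They occur only for $t=t_1<3T$, and have $L^p$ norm at most $Ct\theta_t$ by (6.10).
* Terms $D^iQ\,D^{m-i}(\eta(w))$ with $i\ge1$. By (6.12) and Hölder's inequality, they have norm at most $C_\varepsilon e^{10mT-t}\theta_t$.
* The term $Q\,[P(\eta(w))-\eta'(w)Pw]$. By (6.12), it has norm at most $C_\varepsilon T(\alpha_t+\theta_t)/t^2$.
* The term $Q\,\eta'(w)[Pw-Pv_{[t]}/\ell_{[t]}]$. By (6.11), it has norm at most $CT\theta_t/t$.

Since $t\ge2T$, these bounds prove (6.9).

Next, (6.7) gives

$$|\Gamma|\le1+5\varepsilon\ \text{ on }A_t\ \ (t\ge t_1),\qquad |\Gamma|\le18T/t\ \text{ on }A_t\ \ (t>t_1).$$

In particular $|\Gamma|\le\frac14$ for $t\ge72T$.

For $t>L/2$, (4.1) and (6.9) give $\|PV\|_{L^p(Z\cap A_t)}\le C_{\varepsilon,T}/t$. Since $p>1$, these annuli contribute $o(1)$ to $\int_Z|PV|^p$.

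For $t_1\le t\le L/2$, the inequality $|Pv|^p\le\mathcal D(\Phi,Pv)+p|K||Pv|$ gives

$$\int_{Z\cap A_t}|Pv|^p\le a_t+C|Z_t|^{1/q}.$$

Now use $(x+y)^p\le(1+\varepsilon)x^p+C_\varepsilon y^p$, together with (6.9) and with (6.8) for large $M$. We obtain

$$\int_Z|PV|^p\le(1+C\varepsilon)\sum_{t_1\le t<72T}a_t+\frac12\sum_{72T\le t\le L/2}a_t+\frac{C_\varepsilon}{T^p}N_k(T)+C_\varepsilon e^{-T}+o(1).$$

Adding (6.6) yields

$$E(V)\le8T+p\mu+\Big(C\varepsilon+\frac{C_\varepsilon}T\Big)N_k(T)-\frac12N_k(72T)+C_\varepsilon e^{-T}+o(1).$$

So there is $C_1$, independent of $\varepsilon$, such that for $T\ge T_\varepsilon$ and large $k$,

$$E(V)\le E_*:=8T+p\mu+\Theta,\qquad \Theta:=C_1\varepsilon N(T)-\tfrac12N(72T)+e^{-T/2}. \tag{6.13}$$

Here $|\Theta|\le C$. By (6.3), we may assume $T\le E_*\le10T$.

**Step 4. Test the functional.** The function $\tilde u=E_*^{-1/p}V$ is admissible, so $J(\tilde u)\le S$. We estimate $J(\tilde u)$ from below on two disjoint regions.

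By Lemma 5(d), there is a fixed $t_0$ with $\langle v\rangle_{A_{t_0}}\ge1$ for all large $k$. For large $T$ we have $V=v$ on $A_{t_0}$. Hence

$$\int_{A_{t_0}}(e^{\lambda|\tilde u|^q}-1)\,d\nu\ge\lambda E_*^{1-q}\int_{A_{t_0}}|v|^qd\nu\ge cT^{1-q}. \tag{6.14}$$

On $B(e^{-7T})\setminus Z$ we have $V=W$. By convexity and (6.5),

$$|\tilde u|^q=E_*|W/E_*|^q\ge qW-(q-1)E_*=qU_T(e^{8T}x)+8T-(q-1)\Theta .$$

The height shift $\mu$ has cancelled, because $(q-1)p=q$.

On all of $B(e^{-7T})$ we have $qW-(q-1)E_*\le9qT$. By (6.8) with large $M$,

$$e^{9\lambda qT}\nu(Z)\le C_\varepsilon e^{-T}+o(1).$$

Also $\nu(B(e^{-7T}))\le Ce^{-cT}$. Rescaling and Lemma 6 therefore give

$$\int_{B(e^{-7T})}(e^{\lambda|\tilde u|^q}-1)\,d\nu\ge Se^{-\lambda(q-1)\Theta}-C_\varepsilon e^{-cT}-o(1). \tag{6.15}$$

Add (6.14) and (6.15), and let $k\to\infty$. The number $\Theta$ does not depend on $k$, so

$$cT^{1-q}-C_\varepsilon e^{-cT}\le S\big(1-e^{-\lambda(q-1)\Theta}\big)\le S\lambda(q-1)\,\Theta .$$

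By the definition of $\Theta$, this implies (6.1) for large $T$. ∎

## 7. Proofs of the main results

**Proof of Theorem 1.** Choose $\varepsilon\in(0,\frac1{10})$ with $2C_1\varepsilon<72^{1-q}$, and fix $T\ge T_\varepsilon$. Apply (6.1) at $T,\,72T,\,72^2T,\dots$. For all $j\ge0$ we obtain

$$\frac{c_1}{C_1\varepsilon}(72^jT)^{1-q}\le N(72^jT)\le(2C_1\varepsilon)^jN(T).$$

This is impossible for large $j$. Hence uniform integrability cannot fail, and the theorem follows from the argument at the start of Section 3. ∎

**Proof of Corollary 2.** We follow Struwe's argument [St], with the normalization $\beta_*=\lambda$. By Theorem 1, the set $\mathcal M$ of maximizers is nonempty and compact. Hence

$$\mathcal N=\{u:\|Pu\|_p\le1,\ \operatorname{dist}(u,\mathcal M)\le\delta\}$$

is weakly sequentially compact.

Each $u\in\mathcal N$ lies within $2\delta$ of one of finitely many functions in $C_c^\infty(\Omega)$. For small $\delta$, (A1) therefore bounds $\int_\Omega e^{4\lambda|u|^q}d\nu$ uniformly on $\mathcal N$. It follows that the functionals

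$$J_\beta(u)=\int(e^{\beta|u|^q}-1)\,d\nu,\qquad \lambda\le\beta\le2\lambda,$$

are weakly sequentially continuous on $\mathcal N$, and converge uniformly there to $J$ as $\beta\to\lambda$.

By Theorem 1, the supremum of $J$ over the points of $\mathcal N$ at distance exactly $\delta$ from $\mathcal M$ is less than $S$. So for $\beta$ close to $\lambda$, the maximum of $J_\beta$ on $\mathcal N$ is attained at distance less than $\delta$ from $\mathcal M$. Such a point is a nonzero local maximizer on the unit ball. It has norm one, because $J_\beta(tu)$ is strictly increasing in $t>0$. ∎
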